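\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\BB}{\mathbb B}
\newcommand{\bx}{\mathbf x}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\q}{\mathfrak q}
\newcommand{\Ent}{\operatorname{Ent}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{Log-Sobolev inequalities for repulsive particles, uniformly from the mean-field to the thermodynamic limit}
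\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For mean-field particles, a Polyak-Łojasiewicz (PŁ) inequality for the free energy is now known to yield a log-Sobolev inequality which is uniform in the number $N$ of particles. These results require each particle to interact with a positive fraction of the others. For a gas with short-range forces in a box of side $L$, the corresponding statement is that the log-Sobolev constant has the diffusive order $L^{-2}$. This is classical for lattice gases. In the continuum, a new obstacle appears because the local density is unbounded.

We prove this statement in every dimension $d\ge2$ for a class of finite-range, repulsive, positive definite pair potentials. It holds at every density, above an explicit temperature which does not depend on the density, and for labelled particles. A single constant covers the mean-field limit, moderate interactions and the thermodynamic limit. The main step, valid at every temperature, shows that the Langevin dynamics dissipates entropy at most $CL^2$ times more slowly than the Gibbs sampler, up to an arbitrarily small defect. We also show that for general non-negative potentials the log-Sobolev constant can be exponentially small at all densities and temperatures.
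\end{abstract}

\section{Introduction}

\subsection{Interacting Brownian particles and their scalings}

Let $E=(\R/L\Z)^d$ with $L\ge2$. Let $W\ge0$ be an even $\mathcal C^2$ function supported in the unit ball of $\R^d$, seen as a function on $E$. At inverse temperature $\e>0$, the Gibbs measure of $N$ particles is
\[
\mu(\dd\bx)=Z_N^{-1}e^{-U(\bx)}\dd\bx,\qquad U(\bx)=\e\sum_{i<j}W(x_i-x_j),\qquad \bx\in E^N .
\]
It is the reversible law of the Langevin process
\begin{equation}\label{eq:langevin}
\dd\mathbf X_t=-\na U(\mathbf X_t)\dd t+\sqrt2\,\dd\mathbf B_t .
\end{equation}
After rescaling $E$ to the unit torus, the pair potential becomes $\frac aN L^dW(Lx)$, where $a=\e NL^{-d}$. With $a$ fixed, there are three classical ways to let $N\to\infty$:
\begin{itemize}
\item the \emph{mean-field limit}, where $L$ is fixed;
\item \emph{moderate interactions}~\cite{Oel}, where $L\to\infty$ and $\e\to0$;
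\item the \emph{thermodynamic}, or hydrodynamic, limit~\cite{Var}, where $\e$ and the density $NL^{-d}$ are fixed.
\end{itemize}
In the last regime a typical particle has a bounded number of neighbours, and the force acting on it does not average out.

\subsection{Convergence rates}

Write $\mu[f]=\int f\dd\mu$ and $\Ent_\mu(f)=\mu[f\ln f]-\mu[f]\ln\mu[f]$. The log-Sobolev constant $\lambda_{N,L}$ is the largest $\lambda$ for which the log-Sobolev inequality (LSI)
\[
\Ent_\mu(g^2)\le\frac2\lambda\,\mu[|\na g|^2]
\]
holds for all Lipschitz $g:E^N\to\R$. No symmetry in the labels is imposed on $g$. Equivalently, the law $\nu_t$ of~\eqref{eq:langevin} satisfies $\mathcal H(\nu_t|\mu)\le e^{-2\lambda t}\mathcal H(\nu_0|\mu)$, where $\mathcal H$ is the relative entropy. For independent particles, $\lambda_{N,L}$ is a constant multiple of $L^{-2}$.

\subsection{Motivation and objective}

Delgadino, Gvalani, Pavliotis and Smith~\cite{DGPS} proposed that the log-Sobolev constant of a particle system can be read off the PŁ constant of its free energy. Monmarché~\cite{Mon} proved, for a large class of mean-field energies, that a uniform-in-$N$ LSI is equivalent to a PŁ inequality together with uniqueness of the minimiser. Delgadino, Gvalani and Rosenzweig~\cite{DGR} then identified the limit of the constants on the torus. In our notation, these results take $N\to\infty$ at fixed $L$.

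When the Fourier transform $\widehat W$ is non-negative, the PŁ inequality itself is uniform in $L$, once the diffusive scale is taken into account. Indeed, for a profile $u\ge0$ with mean $a$, the free energy is $\mathcal F(u)=\int u\ln\frac ua+\frac12\int(u-a)W*(u-a)$. The LSI on the torus and Parseval's identity bound its dissipation from below:
\[
\int u\,|\na\ln u+\na W*u|^2\ \ge\ \int\frac{|\na u|^2}{u}+2\int\na u\cdot W*\na u\ \ge\ cL^{-2}\mathcal F(u).
\]
Our objective is to show that the particles inherit this rate without any mean-field approximation.

There are two difficulties. First, in the thermodynamic limit, replacing the particle system by $\mathcal F$ creates errors of order $N$, so a comparison with $\mathcal F$ does not give an LSI. Second, an LSI concerns all initial laws, including those with arbitrarily dense clusters or walls. The field felt by one particle is then unbounded, and the conditional law of this particle satisfies no useful LSI. This is a real obstruction: for some potentials such clusters are metastable, however small the average density is.

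\subsection{Overview of our results and organisation}

Our main result, Theorem~\ref{thm:final}, states that $\lambda_{N,L}$ is of order $L^{-2}$ for a class of repulsive potentials, as soon as $\e\le\e_0$. The threshold $\e_0$ is explicit and depends only on $W$. Given $W$, the constants depend only on an upper bound on $a$, so the three regimes above are covered at once.

The proof combines two results, stated in Section~\ref{sec:results}. Theorem~\ref{thm:tensor} is an approximate tensorisation of entropy, valid at all densities. Theorem~\ref{thm:compare}, the core of this work, bounds the one-particle conditional entropies by the full Dirichlet form. Section~\ref{sec:counter} gives a counter-example for general non-negative potentials. Theorem~\ref{thm:compare} is proven in Section~\ref{sec:compare}, and the remaining proofs are in Section~\ref{sec:other}.

\subsection{Related works}

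Uniform mean-field LSI were obtained under smallness conditions in~\cite{GLWZ}, for flat-convex energies in~\cite{Wang,CNZ}, and up to a phase transition in~\cite{BBD,Mon,DGR}. Singular mean-field interactions are treated in~\cite{Ros,GLNW}. These works do not give the order $L^{-2}$ when the range of the interaction is microscopic.

For conservative lattice systems, the diffusive spectral gap and LSI go back to Lu and Yau~\cite{LY,Yau}; see also~\cite{CMR,MO}. In the continuum, the volume-uniform estimates that we know of concern non-local dynamics, in which particles are created and destroyed or jump across the box~\cite{BCC,BCDP,DP,KKO}. We are not aware of a previous diffusive LSI for~\eqref{eq:langevin} in dimension $d\ge2$ with a non-zero pair potential, even at small positive density.

Kondratiev, Kuna and Ohlerich~\cite{KKO} observed that positive definiteness of the Mayer function $1-e^{-\e W}$ gives a spectral gap for birth-and-death dynamics at every activity. We use the same condition, which is a continuous version of the one-positive-eigenvalue condition of~\cite{ALOV,BH}. For symmetric functions, our proof of Theorem~\ref{thm:tensor} is the trickle-down argument of Oppenheim~\cite{Opp} followed by the entropy argument of Cryan, Guo and Mousa~\cite{CGM}. One more estimate is needed for labelled particles.

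Passing from non-local to local moves by a moving particle lemma is standard on lattices, see for instance~\cite{LY,BBD2}. Theorem~\ref{thm:compare} is our substitute for this step. Its proof borrows Ruelle's superstability bound~\cite{Rue}, the cut-offs and exponential weights of Schrödinger operator theory, and the projection onto a density constraint used in models of crowd motion~\cite{MRS}.

\section{Results for the diffusive inequality}\label{sec:results}

\subsection{Repulsive potentials}

The following condition is in force everywhere except in Section~\ref{sec:counter}.

\begin{assumption}\label{ass}
We have $d\ge2$. The potential $W$ is continuous, radial, non-increasing in $|x|$ and supported in the unit ball, with $W(0)=1$. For some $s>1+d/2$, the function $k\mapsto(1+|k|)^{2s}\widehat W(k)$ is bounded above and below by positive constants.
\end{assumption}

It implies that $W\in\mathcal C^2$ and $0\le W\le1$.

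\begin{example}
The Wendland potential $W(x)=(1-|x|)_+^{p}(1+p|x|)$ with $p=\lfloor d/2\rfloor+3$ satisfies Assumption~\ref{ass} with $2s=d+3$, see~\cite[Theorem 10.35]{Wen}.
\end{example}

Since $2s>d$, we have $\widehat W*\widehat W\le C\widehat W$. Hence
\[
\e_0:=\inf_{k\in\R^d}\ \widehat W(k)\big/\widehat{W^2}(k)
\]
is positive. Moreover $\e_0\le1$, because $\widehat W$ and $\widehat{W^2}$ have the same integral.

We fix an arbitrary $A\ge1$ and consider parameters such that
\begin{equation}\label{eq:range}
L\ge2,\qquad 0<\e\le A,\qquad \e N\le AL^d .
\end{equation}
The letters $c,C$ denote positive constants which depend only on $(d,W,A)$ and may change from line to line. Any further dependence is shown by a subscript.

To a configuration of at most $N$ particles we associate its mass and its field,
\[
\pi=\e\sum_i\delta_{x_i},\qquad h=W*\pi .
\]
Since $h\ge0$ and $\int_Eh\le CL^d$, Jensen's inequality gives
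\begin{equation}\label{eq:jensen}
cL^d\le\int_Se^{-h}\le L^d\qquad\text{whenever }S\subset E\text{ and }|S|\ge L^d/2 .
\end{equation}
Let $\bx^{-i}$ be the configuration $\bx$ without particle $i$, and $h^{-i}$ its field. The conditional law of $x_i$ under $\mu$ is $\mu_i\propto e^{-h^{-i}}$. By~\eqref{eq:jensen}, its density is at most $CL^{-d}$. We set
\[
\mathcal T(g)=\sum_{i=1}^N\mu\big[\Ent_{\mu_i}(g^2)\big].
\]

\subsection{Intermediary results}

\begin{theorem}[Tensorisation]\label{thm:tensor}
Assume~\eqref{eq:range} and that $1-e^{-\e W}$ is positive definite. Then $\Ent_\mu(g^2)\le C\,\mathcal T(g)$ for all Lipschitz $g$. The positive definiteness holds whenever $\e\le\e_0$.
\end{theorem}

\begin{theorem}[Comparison]\label{thm:compare}
Assume~\eqref{eq:range}. For all $\delta>0$ and all Lipschitz $g$,
\[
\mathcal T(g)\le C_\delta L^2\mu[|\na g|^2]+\delta\big(\Ent_\mu(g^2)+\mu[g^2]\big).
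\]
\end{theorem}

Since $A$ is arbitrary, Theorem~\ref{thm:compare} holds at every temperature and every density.

\subsection{Final general result}

\begin{theorem}\label{thm:final}
Under Assumption~\ref{ass}, for every $A\ge1$ there exists $C=C(d,W,A)$ such that, for all $\e\in(0,\e_0]$, $L\ge2$ and $1\le N\le AL^d/\e$,
\[
\frac1{CL^2}\ \le\ \lambda_{N,L}\ \le\ \frac C{L^2}.
\]
The spectral gap satisfies the same bounds. The condition $\e\le\e_0$ can be replaced by the requirement that $\e\le A$ and $1-e^{-\e W}$ is positive definite.
\end{theorem}

For a gas with density $\rho$ and inverse temperature $\e\le\e_0$, the theorem applies with $A=\max(1,\e\rho)$. On the unit torus with pair potential $\frac aN\ell^{-d}W(x/\ell)$, it gives an LSI with a constant independent of both $N$ and the range $\ell\le1/2$, provided $N\ell^d\ge a/\e_0$.

\begin{corollary}\label{cor:mix}
In the setting of Theorem~\ref{thm:final}, for every initial law and all $t\ge0$,
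\[
\|\nu_t-\mu\|_{TV}\le CLN^{3/2}e^{-t/(CL^2)} .
\]
\end{corollary}

\begin{remark}
We do not identify a limit for $L^2\lambda_{N,L}$, and our constants deteriorate as $A\to\infty$. Attractive interactions are not covered.
\end{remark}

\section{Counter-example for general non-negative potentials}\label{sec:counter}

No condition of small density or high temperature can replace Assumption~\ref{ass}.

\begin{proposition}\label{prop:counter}
Let $W\ge0$ be even, $\mathcal C^2$ and supported in the unit ball, with $\na^2W(0)$ positive definite. For all $\e,\rho>0$ there is $c>0$ such that $\lambda_{N,L}\le e^{-cN}$ when $N=\lfloor\rho L^d\rfloor$ and $L$ is large.
\end{proposition}

\begin{proof}
Here constants depend on $W,\e,\rho$. Choose $r$ such that $\na^2W\ge c$ on the ball of radius $4r$. Let $\Delta=\max_i|x_i-x_1|$ and $\mathcal A=\{\Delta\le2r\}$. In the coordinates $(x_i-x_1)_{i\ge2}$, the law $\mu(\cdot|\mathcal A)$ is even and has a convex support. For a direction $v$ with $v_1=0$ and for every $k$,
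\[
v\cdot\na^2U\,v\ge c\sum_{i<j}|v_i-v_j|^2\ge cN|v_k|^2\qquad\text{on }\mathcal A .
\]
The Bakry-Émery criterion and Herbst's argument give $\mu(\Delta\ge r|\mathcal A)\le CNe^{-cN}$. Therefore $g=\min(1,(2-\Delta/r)_+)$ satisfies $\mu[|\na g|^2]\le CNe^{-cN}\mu[g^2]$. On the other hand,~\eqref{eq:jensen} still holds and gives $\mu(\mathcal A)\le CL^{-d}\le1/2$. Since $g$ vanishes outside $\mathcal A$, Jensen's inequality yields $\Ent_\mu(g^2)\ge\mu[g^2]\ln2$.
\end{proof}

\section{Proof for the comparison inequality}\label{sec:compare}

We have to move one particle across the torus in the field of the others. Section~\ref{sec:reg} shows that abrupt variations of the density have a large Dirichlet energy, and Section~\ref{sec:high} does the same for regions of very high density. Section~\ref{sec:blocked} deduces that few straight segments are blocked by the field. Section~\ref{sec:one} proves a one-particle LSI whose defect is carried by the places from which many segments are blocked.

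\subsection{Notation}

As $0\le h\le AL^d$, the Holley-Stroock lemma applied to each $\mu_i$ proves Theorem~\ref{thm:compare} for bounded $L$. We thus assume that $L$ exceeds a constant depending on $(d,W,A,\delta)$, which is chosen last. By density and homogeneity, we fix a smooth $g>0$ with $\mu[g^2]=1$. We write $\nu=g^2\mu$ and $H=\Ent_\mu(g^2)$.

Let $\BB(x,r)$ denote Euclidean balls. Choose $r_*\in(0,1)$ and $r_0\le r_*/4$ such that $W\ge1/2$ on $\BB(0,r_0)$, and $|\na W(x)|\ge c$ when $||x|-r_*|\le2r_0$. Partition $[0,L)^d$ into equal half-open dyadic cubes with diameter in $(r_0/2,r_0]$, called \emph{cells}. Cells, $\pi$ and $h$ are extended periodically to $\R^d$. Unless stated otherwise, sums run over the cells of one period. A cell $B$ has centre $z_B$, and we set $B^+=\BB(z_B,5)$.

Fix a smooth radial $\zeta$ with $\1_{\BB(0,3)}\le\zeta\le\1_{\BB(0,4)}$ and define the local densities
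\[
u_B=\zeta*\pi(z_B),\qquad \tilde u_B=\zeta(\cdot/2)*\pi(z_B).
\]
The following facts are immediate and will be used without comment.
\begin{itemize}
\item We have $\pi(B)\le u_B$. On $\BB(z_B,2)$, $h\le u_B$ and $|\na h|\le Cu_B$. On $B^+$, $h\le\tilde u_B$.
\item If the closures of $B$ and $B'$ meet, then $u_{B'}\le\tilde u_B$.
\item For some constant $C_1$, there is always a cell $B'\subset B^+$ with $\pi(B')\ge u_B/C_1$.
\end{itemize}

For a constant $\gamma\in(0,1]$ fixed below, let $\chi(x)=1/\sum_be^{b\cdot x}$, where $b$ runs over $\pm\gamma$ times the coordinate vectors. Let $w_B$ be the periodisation of $\chi^2(\cdot-z_B)$. For Lipschitz $\phi:E^N\to\R$, set
\[
\D(\phi)=\e\,\mu[|\na\phi|^2],\qquad \D_B(\phi)=\e\sum_i\mu\big[w_B(x_i)|\na_i\phi|^2\big].
\]
Then $w_B\ge c$ on $B^+$, and $\sum_B\D_B\le C\D$. Finally, set
\[
\tau=\ln L,\quad \Lambda=12(2^d+2)^2,\quad T=3\tau/\Lambda,\quad \kappa=A\Lambda(d+1),\quad \eta=\e L^{-2d-2}.
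\]
Since $e^{-1/\e}\le\e\le A$, we have $e^{-\kappa T/\e}\le\eta$.

\subsection{Local regularity of the density}\label{sec:reg}

We measure the roughness of $\pi$ near $B$ by $G_B=\|\chi(\cdot-z_B)\na\pi\|_{H^{-s}(\R^d)}^2$. This is a bounded function of $\bx$, because $s>1+d/2$.

\begin{lemma}\label{lem:reg}
One can choose $\gamma$ so that the following holds. For $\psi\in\mathcal C_c^\infty(\R^d)$ and $|x-z_B|\le1$,
\begin{equation}\label{eq:pointwise}
\Big|\psi*\pi(x)-\frac{\int\psi}{\int\zeta}\,u_B\Big|\le C_\psi\sqrt{G_B},\qquad \int_Ew_B\,\dd\pi\le C\big(u_B+\sqrt{G_B}\big).
\end{equation}
For all Lipschitz $\phi$,
\begin{equation}\label{eq:witten}
\mu[\phi^2G_B]\le C\D_B(\phi)+C\mu[\phi^2(1+u_B)].
\end{equation}
\end{lemma}

\begin{proof}
Take $z_B=0$, and let $\Phi=\chi\na\pi$. With $p_b(x)=\chi(x)e^{b\cdot x}$ and $W_b(x)=e^{-b\cdot x}W(x)$, we have $\sum_bp_b=1$ and
\[
\chi\na h=W*\Phi+\sum_bp_b\,(W_b-W)*\Phi .
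\]
Each derivative of $p_b$ is bounded uniformly in $\gamma$. The Fourier transform of $W_b-W=W\cdot(e^{-b\cdot x}-1)\zeta$ is bounded by $C\gamma(1+|k|)^{-2s}$. The last sum therefore has $H^s$ norm at most $C\gamma\sqrt{G_B}$. Since $\langle\Phi,W*\Phi\rangle\ge cG_B$, we can fix $\gamma$ so that
\begin{equation}\label{eq:garding}
-\int_E\na\cdot(w_B\na h)\,\dd\pi=\langle\Phi,\chi\na h\rangle\ge cG_B .
\end{equation}

Testing $\Phi$ against $\psi(x-\cdot)/\chi$ gives $|\na(\psi*\pi)(x)|\le C_\psi e^{\gamma|x|_\infty}\sqrt{G_B}$ on $\R^d$. The first bound in~\eqref{eq:pointwise} follows by comparing both $\psi*\pi(x)\int\zeta$ and $u_B\int\psi$ with $\psi*\zeta*\pi(x)$. For the second,
\[
\int_{\R^d}\chi^2\dd\pi\le C\int_{\R^d}\chi^2\,\zeta*\pi\le C\int_{\R^d}e^{-2\gamma|x|_\infty}\big(u_B+|x|e^{\gamma|x|_\infty}\sqrt{G_B}\big)\dd x .
\]

Consider the vector field $V_i=w_B(x_i)\na_iU$. Integration by parts and Young's inequality give
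\[
\mu[\phi^2(V\cdot\na U-\na\cdot V)]=2\mu[\phi V\cdot\na\phi]\le\mu[\phi^2V\cdot\na U]+\e^{-1}\D_B(\phi).
\]
As $\na W(0)=0$, the quantity $-\e\na\cdot V$ equals the left-hand side of~\eqref{eq:garding} plus $\e\Delta W(0)\int w_B\dd\pi$. Thus $\mu[\phi^2G_B]\le C\D_B(\phi)+C\mu[\phi^2(u_B+\sqrt{G_B})]$, and the square root can be absorbed in the left-hand side.
\end{proof}

The quantity $Y_B=\tilde u_B-(2^d+1)u_B$ detects a jump of the density near $B$.

\begin{lemma}\label{lem:jump}
We have $\nu(Y_B\ge T)\le C\D_B(g)+CL^d\eta$.
\end{lemma}

\begin{proof}
Let $\vartheta=\exp(-\kappa(T-Y_B)_+/\e)$. Then $\vartheta\le1$ and $|\na_i\ln\vartheta|\le C$, so that $\D_B(g\vartheta)\le2\D_B(g)+C\nu[\vartheta^2\int w_B\dd\pi]$. Apply~\eqref{eq:witten} to $g\vartheta$, use~\eqref{eq:pointwise} and absorb $\sqrt{G_B}$ again. This gives
\[
\nu\big[\vartheta^2\big(G_B-C(1+u_B)\big)\big]\le C\D_B(g).
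\]
By~\eqref{eq:pointwise}, $Y_B+u_B\le C\sqrt{G_B}$. On $\{Y_B\ge T/2\}$, the factor multiplying $\vartheta^2$ is therefore at least $1$, since $L$ is large. Elsewhere it is at least $-CL^d$, and $\vartheta^2\le\eta$. As $\vartheta=1$ on $\{Y_B\ge T\}$, the lemma follows.
\end{proof}

\subsection{High densities}\label{sec:high}

Let $X_t=\sum_B\pi(B)^2\1_{\pi(B)\ge t}$. Throughout this section $t\ge t_1$, where $t_1\ge2\max(A,C_1)$ is a large constant. We first show that the dynamics dissolves very dense regions in a time of order $L^2$.

\begin{lemma}\label{lem:proj}
There is a constant $\alpha>0$ such that, for all $t\ge t_1$ and all Lipschitz $\phi$,
\[
\mu[\phi^2X_{t^2}]\le Ct^{-\alpha}\big(\mu[\phi^2X_t]+L^2\D(\phi)\big).
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be large. Until it is fixed in Step 3, constants do not depend on it. Take a non-zero smooth $\psi$ with $0\le\psi\le\1_{\BB(0,r_0)}$, and set $2c_0=\int\psi/\int\zeta$. Call a cell $B$ \emph{regular} if $\pi(\BB(x,r_0))\ge c_0\pi(B)$ for all $x\in\BB(z_B,1)$. Split $X_{\Gamma t}=X^{\rm reg}+X^{\rm irr}$ accordingly.

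\emph{Step 1: irregular cells.} By~\eqref{eq:pointwise}, an irregular cell satisfies $\pi(B)^2\le CG_B$. Apply~\eqref{eq:witten} to $\phi\,\vartheta(u_B)$, where $\vartheta$ is a $1$-Lipschitz cut-off equal to $0$ below $\Gamma t/2$ and to $1$ above $\Gamma t$. Since $|\na\zeta|^2\le C\zeta$, summing over $B$ gives
\begin{equation}\label{eq:irr}
\mu[\phi^2X^{\rm irr}]\le C\D(\phi)+C\sum_B\mu[\phi^2u_B\1_{u_B\ge\Gamma t/2}]\le C\D(\phi)+\frac C\Gamma\mu[\phi^2X_t].
\end{equation}

\emph{Step 2: regular cells.} Consider the assignments $i\mapsto B(i)$ of particles to cells in which each cell receives at most $\lceil2t/\e\rceil$ particles. They exist because $t\ge A$. Let
\[
\Psi(\bx)=\min\ \frac12\sum_i\operatorname{dist}(x_i,B(i))^2,
\]
the minimum being over these assignments. The function $\Psi$ is semi-concave. Hence it is twice differentiable almost everywhere, and the singular part of its distributional Laplacian is non-positive. With $\Delta\Psi$ the pointwise Laplacian, this gives
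\begin{equation}\label{eq:ipp}
\mu[\phi^2(\na U\cdot\na\Psi-\Delta\Psi)]\le2\mu[\phi\na\phi\cdot\na\Psi].
\end{equation}

Fix a point of twice differentiability at which no particle lies on the boundary of a cell. Take an optimal assignment, and let $y_i=x_i+v_i$ be a point of $\overline{B(i)}$ closest to $x_i$. Say that $i$ \emph{moves} if $v_i\neq0$. The function $\bx'\mapsto\frac12\sum_{i\text{ moves}}|x_i'-y_i|^2$ touches $\Psi$ from above near $\bx$. So $\na_i\Psi=-v_i$, and $\Delta\Psi$ is at most $d$ times the number of moving particles.

Let $\Omega$ be the set of cells which receive exactly $\lceil2t/\e\rceil$ particles. By optimality, every moving particle is located in $\Omega$. Hence every particle assigned to $\Omega$ is located in $\Omega$, and
$2t\,\#\Omega\le\pi(\Omega)\le t\,\#\Omega+X_t/t$. It follows that
\begin{equation}\label{eq:omega}
t^2\#\Omega\le X_t,\qquad \e\Delta\Psi\le CX_t,\qquad \e|\na\Psi|^2\le CL^2X_t/t .
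\end{equation}

Next, we lift interacting particles to nearby points of $\R^d$ and write
\begin{equation}\label{eq:virial}
\e\na U\cdot\na\Psi=\e^2\sum_{i<j}|\na W(x_i-x_j)|\,\frac{(x_i-x_j)\cdot(y_i-y_j)-|x_i-x_j|^2}{|x_i-x_j|}.
\end{equation}
Permuting the targets of two or three particles cannot lower the cost. This gives
\begin{equation}\label{eq:cyclic}
(x_i-x_j)\cdot(y_i-y_j)\ge0,\qquad (x_k-x_j)\cdot(y_k-y_j)\ge(x_k-x_i)\cdot(y_i-y_j).
\end{equation}
Each term in~\eqref{eq:virial} is thus at least $-C\e^2$. It vanishes unless $|x_i-x_j|\le1$ and one of the two particles moves. The negative terms therefore add up to at least $-C(t^2\#\Omega+X_t)\ge-CX_t$.

Now let $B$ be regular with $\pi(B)\ge\Gamma t$, and let $x_j\in B$. The particles of $B$ are assigned to at least $\Gamma/3$ distinct cells, so some $x_i\in B$ satisfies $|y_i-y_j|\ge c\Gamma^{1/d}$. Let $\omega$ be the unit vector in the direction of $y_i-y_j$. At least $c_0\pi(B)/\e$ particles $x_k$ lie in $\BB(z_B+r_*\omega,r_0)$. For each of them, $|x_k-x_j-r_*\omega|\le2r_0$ and $(x_k-x_i)\cdot\omega\ge r_*/2$. By~\eqref{eq:cyclic}, the pair $\{j,k\}$ contributes at least $c\e^2\Gamma^{1/d}$ to~\eqref{eq:virial} when $\Gamma$ is large. Each pair is counted at most twice, so
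\[
\e\na U\cdot\na\Psi\ge c\Gamma^{1/d}X^{\rm reg}-CX_t .
\]
Together with~\eqref{eq:ipp},~\eqref{eq:omega} and Young's inequality, this yields
\begin{equation}\label{eq:reg}
\mu[\phi^2X^{\rm reg}]\le C\Gamma^{-1/d}\big(\mu[\phi^2X_t]+t^{-1}L^2\D(\phi)\big).
\end{equation}

\emph{Step 3: iteration.} If $t>AL^d$ then $X_{\Gamma t}=0$. Otherwise $1\le CL^2t^{-1/d}$. By~\eqref{eq:irr} and~\eqref{eq:reg}, we can thus fix $\Gamma$ so that, for all $t\ge t_1$,
\[
\mu[\phi^2X_{\Gamma t}]\le\tfrac12\mu[\phi^2X_t]+Ct^{-1/d}L^2\D(\phi).
\]
Iterating $\lfloor\ln t/\ln\Gamma\rfloor$ times proves the lemma with $\alpha=\min(1/d,\ln2/\ln\Gamma)$.
\end{proof}

For fixed $t$ and $\e$, the term $\mu[\phi^2X_t]$ is proportional to the volume even at equilibrium. We now remove this contribution. Let $\M_B=\sup_{r\ge1}r^{-d}\pi(\BB(z_B,r))$, so that $u_B\le C\M_B$.

\begin{proposition}\label{prop:high}
Let $D\subset E$ be a union of cells depending measurably on $\bx$, and let $\beta=|D|L^{-d}$. For all $\delta>0$,
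\[
\nu\Big[\sum_{B\subset D}\M_B^2\Big]\le C_\delta L^d\nu[\beta^{1-1/d}]+CL^2\D(g)+\delta\e(H+1).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: an entropy bound.} By~\eqref{eq:jensen}, $Z_{k+1}\ge cL^dZ_k$ for $k<N$. Moreover $W\ge0$, and $W\ge1/2$ within a cell. Hence, under $\mu$, the probability that given distinct cells contain exactly $n_1,n_2,\ldots\ge2$ particles is at most $\prod_l(C/\e)^{n_l}e^{-\e n_l^2/8}/n_l!$. Summing over the set of cells with $\pi(B)\ge t$, and enlarging $t_1$ if needed,
\[
\mu\big[e^{X_t/(16\e)}\big]\le\Big(1+\sum_{n\ge t/\e}\frac{(C/\e)^n}{n!}e^{-\e n^2/16}\Big)^{CL^d}\le\exp(L^de^{-t}).
\]
The entropy inequality $\nu[F]\le H+\ln\mu[e^F]$ then gives
\begin{equation}\label{eq:entropy}
\nu\big[(X_t-16\e L^de^{-t})_+\big]\le16\e(H+1).
\end{equation}

\emph{Step 2: a cut-off.} Let $\xi=\xi_t=L^dt^{-4d}$. We claim that
\begin{equation}\label{eq:excess}
\nu\big[(X_{t^2}-\xi_t)_+\big]\le Ct^{-\alpha}\big(L^2\D(g)+\e(H+1)\big).
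\end{equation}
If $t\ge d\tau$, this follows from Lemma~\ref{lem:proj} with $\phi=g$ and from~\eqref{eq:entropy}.

If $t<d\tau$, then $\xi\ge L^{3/2}$ and $t^2\le\sqrt\xi$, since $L$ is large. The function $\tilde X=\sum_B(u_B-t^2/2)_+^2$ satisfies
\[
X_{t^2}/4\le\tilde X\le CX_t,\qquad \e|\na\tilde X|^2\le C\tilde X\max_Bu_B\le C\tilde X\big(t^2+\tilde X^{1/2}\big).
\]
Let $\vartheta=\min(1,(8\tilde X/\xi-1)_+)$. It equals $1$ when $X_{t^2}\ge\xi$, and $X_t\ge c\xi$ on its support. Furthermore $L^2\e|\na\vartheta|^2\le CL^2\xi^{-1/2}\le C\xi$. Lemma~\ref{lem:proj} with $\phi=g\vartheta$ therefore gives
\[
\nu[(X_{t^2}-\xi)_+]\le Ct^{-\alpha}\big(L^2\D(g)+\nu[X_t\1_{X_t\ge c\xi}]\big).
\]
For $t_1$ large we have $c\xi\ge32AL^de^{-t}$, and~\eqref{eq:entropy} proves the claim.

\emph{Step 3: choice of the level.} Separate the cells with $\pi(B)\ge t^2$ from the others. The Hardy-Littlewood maximal inequality in $L^2$ gives $\sum_{B\subset D}\M_B^2\le Ct^4\beta L^d+CX_{t^2}$. Let $t_0\ge t_1$. When $\beta>0$, choose $t\in\{2^nt_0,\ n\ge0\}$ between $t_0\beta^{-1/(4d)}$ and twice this number. Then $\xi_t\le\beta L^d$, so that
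\[
\sum_{B\subset D}\M_B^2\le Ct_0^4L^d\beta^{1-1/d}+C\sum_{t=2^nt_0}(X_{t^2}-\xi_t)_+ .
\]
Apply~\eqref{eq:excess} and take $t_0$ large in terms of $\delta$.
\end{proof}

\subsection{Blocked segments}\label{sec:blocked}

Let $j_*$ be the largest integer with $2^{j_*}\le\sqrt L$. For $0\le j\le j_*$, a \emph{cube of level $j$} is a dyadic cube $Q\subset[0,L)^d$ with side $R_j=2^{-j}L\ge\sqrt L$. Its concentric dilates in $\R^d$ are written $3Q$ and $4Q$. For constants $K$ large and $\theta$ small, to be fixed in Proposition~\ref{prop:blocked}, set
\[
K_j=2^{j/2}K\le L,\qquad \rho_j=\theta\ln K_j,\qquad f_j(t)=\ln\Big(1+\frac{\tau e^{\Lambda t}}{K_jR_j}\Big).
\]
Both $f_j$ and $\ln f_j$ are increasing and $\Lambda$-Lipschitz. For a segment of $\R^d$, let $S_j[x,y]$ be the sum of $f_j(u_B)$ over the cells which meet it. The segment is \emph{blocked} at level $j$ if $S_j[x,y]\ge\tau$, and \emph{open} otherwise.

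This definition changes little when one particle is removed, and it controls the resistance of open segments. More precisely, for any numbers $t_l\ge0$,
\begin{equation}\label{eq:resist}
\sum_lf_j(t_l)<\tau\qquad\Longrightarrow\qquad \max_lt_l\le T\quad\text{and}\quad\sum_le^{t_l}\le3K_jR_j .
\end{equation}
Indeed, $a_l=\tau e^{\Lambda t_l}/(K_jR_j)$ is less than $L$, so $e^{\Lambda t_l}\le L^3$. The terms with $a_l\le1$ satisfy $a_l\le2f_j(t_l)$ and contribute at most $2K_jR_j$. There are at most $2\tau$ other terms, each with $e^{t_l}\le L^{1/4}$.

For $Q$ of level $j$, let $b_Q$ be the probability that the segment between two independent uniform points of $3Q$ is blocked at level $j$. Call $Q$ \emph{dense} if $\pi(4Q)>\rho_j|Q|$.

\begin{proposition}\label{prop:blocked}
The constants $\theta$ and $K$ can be chosen so that $\rho_0\ge4^dA$ and, for all $j\le j_*$,
\[
\sum_{Q\text{ of level }j}|Q|\,\nu\big[b_Q\1_{Q\text{ not dense}}\big]\le C2^{-j}L^2\D(g)+C\e/L .
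\]
\end{proposition}

The idea is that the particles which first obstruct a path can escape backwards along it to a place of low density, and this lowers their energy.

\begin{proof}
Until Step 4, constants do not depend on $K$ or $\theta$. Fix $j$ and $Q$, and drop the index $j$ from $R$, $f$ and $S$. Let $\D_Q=\sum_{B\subset3Q}\D_B(g)$ and $M=\ln K_j/(2\Lambda)$. Define
\[
\sigma=e^{-(\pi(4Q)-\rho_j|Q|)_+/\e},\qquad \Theta(S)=e^{-\kappa(\tau-S)_+/\e}.
\]
Let $y_0,y_1,y_2$ be independent and uniform in $3Q$, with expectation $\EE$. We will bound
\[
\bar b=\EE\,\nu\big[\sigma\,\Theta(S[y_1,y_2])\big]\ \ge\ \nu[b_Q\1_{Q\text{ not dense}}].
\]

\emph{Step 1: weights along a path.} List in order the cells met by $[y_0,y_1]$ and then those met by $[y_1,y_2]$, as $B_0,\dots,B_n$. Then $n\le CR$, and consecutive cells touch. For each $t\in[0,1]$, the point $y_0+t(y_1-y_0)$ has a density bounded by $CR^{-d}$. Hence a given cell appears in the list with probability at most $CR^{1-d}$, and
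\begin{equation}\label{eq:traffic}
\EE\sum_k\D_{B_k}(g)\le CR^{1-d}\D_Q .
\end{equation}
By Markov's inequality, there is a constant $C_0$ with the following property: if $\pi(4Q)\le2\rho_j|Q|$, the event $\mathcal O=\{\tilde u_{B_0}\le C_0\rho_j\}$ has probability at least $1/2$ with respect to $y_0$. If instead $\pi(4Q)>2\rho_j|Q|$, then $\sigma\le e^{-L/\e}\le\eta$, provided $\rho_0\ge1$. We require $C_0\theta\le1/4$, so that $C_0\rho_j\le\tau/4$.

Set $\Theta^*=\sigma\max\big(\Theta(S[y_0,y_1]),\Theta(S[y_1,y_2])\big)$, which satisfies $\EE\nu[\Theta^*]\le2\bar b$. Define
\[
q_k=\frac{\Theta^*}{\tau}\,\min\Big(f(u_{B_k}),\Big(\tau-\sum_{l<k}f(u_{B_l})\Big)_+\Big)\,\1_{\mathcal O}\,\1_{\tilde u_{B_k}\le\tau/4}.
\]
Then $\sum_kq_k\le\Theta^*\1_{\mathcal O}\le1$. Removing one particle changes $S$ and $\pi(4Q)$ by at most $C\e$, and each $f(u_{B_k})$ by a bounded factor. It can only increase the positive part and the indicators. Therefore
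\begin{equation}\label{eq:robust}
q_k(\bx)\le Cq_k(\bx^{-i}),\qquad \Theta^*(\bx^{-i})\le C\Theta^*(\bx).
\end{equation}
We now estimate $\Sigma=\EE\,\nu\big[\sum_kq_k\1_{u_{B_k}\ge M}\big]$ from both sides.

\emph{Step 2: lower bound.} Suppose that $\mathcal O$ holds and that $Y_{B_l}<T$ for all $l$. Then the last indicator in $q_k$ can be dropped. This is clear for $k=0$. For $k\ge1$, if the minimum is positive, then~\eqref{eq:resist} gives $u_{B_{k-1}}\le T$. It follows that $u_{B_k}\le\tilde u_{B_{k-1}}\le(2^d+2)T$, and then $\tilde u_{B_k}\le(2^d+2)^2T=\tau/4$. Since $\Theta(\tau/2)\le\eta$, we obtain in this case
\[
\sum_kq_k=\Theta^*\min\Big(1,\frac{S[y_0,y_1]+S[y_1,y_2]}\tau\Big)\ge\frac12\sigma\,\Theta(S[y_1,y_2])-\eta .
\]
The point $y_0$ is independent of $(y_1,y_2)$. Lemma~\ref{lem:jump} and~\eqref{eq:traffic} thus give
\[
\EE\,\nu\Big[\sum_kq_k\Big]\ge\frac{\bar b}4-CR^{1-d}\D_Q-CL^{d+1}\eta .
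\]
The indices with $u_{B_k}<M$ contribute at most $CR\,\Theta^*f(M)/\tau\le CK^{-1/2}\Theta^*$ to $\sum_kq_k$. For $K$ large, we conclude that
\begin{equation}\label{eq:lower}
\Sigma\ge\frac{\bar b}8-CR^{1-d}\D_Q-CL^{d+1}\eta .
\end{equation}

\emph{Step 3: upper bound.} If $u_B\ge M$, some cell in $B^+$ has mass at least $M/C_1$. Each of its particles feels a field at least $(M/C_1-A)/2$ from the others. For $K$ large, this gives
\[
\1_{u_B\ge M}\le e^{-cM}\e\sum_i\1_{B^+}(x_i)\,e^{h^{-i}(x_i)} .
\]
Using~\eqref{eq:robust} and $U(\bx)=U(\bx^{-i})+h^{-i}(x_i)$, we get
\begin{equation}\label{eq:palm}
\Sigma\le Ce^{-cM}\,\EE\,\e\sum_i\int\frac{e^{-U(\bx^{-i})}}{Z_N}\sum_kq_k(\bx^{-i})\Big(\int_{B_k^+}g^2\,\dd x_i\Big)\dd\bx^{-i}.
\end{equation}

Fix $\bx^{-i}$ and $k$ with $q_k(\bx^{-i})>0$. In this paragraph, $h$, $u$ and $\tilde u$ are computed from $\bx^{-i}$. Let $\varphi$ be $g$ as a function of $x_i$, let $\varphi_l$ be its mean on $B_l$, and let $F_l=\int_{B_l^+}e^{-h}|\na\varphi|^2$. The Poincaré inequality on balls gives
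\[
|\varphi_{l+1}-\varphi_l|^2\le Ce^{u_{B_l}}F_l,\qquad \int_{B_k^+}\varphi^2\le C\varphi_k^2+CL^{1/4}F_k .
\]
Moreover $h\le C_0\rho_j$ on $B_0$, and $\sum_{l<k}e^{u_{B_l}}\le3K_jR$ by~\eqref{eq:resist}. The Cauchy-Schwarz inequality along the path yields
\[
\int_{B_k^+}\varphi^2\le Ce^{C_0\rho_j}\int_{B_0}\varphi^2e^{-h}+CK_jR\sum_{l=0}^nF_l .
\]

Insert this bound in~\eqref{eq:palm}. For the first term, $\sum_kq_k(\bx^{-i})>0$ forces $\pi(B_0)\le C_0\rho_j+A$ in the configuration $\bx$. By~\eqref{eq:robust}, it follows that $\e\sum_i\1_{B_0}(x_i)\sum_kq_k(\bx^{-i})\le C\rho_j\Theta^*(\bx)$. For the second term, use $\sum_kq_k\le1$ and~\eqref{eq:traffic}. We obtain
\begin{equation}\label{eq:upper}
\Sigma\le C\rho_je^{C_0\rho_j-cM}\,\bar b+CK_jR^{2-d}\D_Q .
\end{equation}

\emph{Step 4: conclusion.} Fix $\theta$ so small that also $C_0\rho_j\le cM/2$. Then fix $K$ so large that $\rho_0\ge4^dA$ and the coefficient of $\bar b$ in~\eqref{eq:upper} is at most $1/16$ for every $j$. Comparing with~\eqref{eq:lower} gives $\bar b\le CK_jR^{2-d}\D_Q+CL^{d+1}\eta$. Multiply by $R^d$ and sum over $Q$, using $\sum_Q\D_Q\le C\D(g)$ and $K_jR^2\le K2^{-j}L^2$.
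\end{proof}

Let $Q$ be of level $j$. A cell $B\subset Q$ is \emph{trapped at level $j$} if, for every $x\in B$, the segment $[x,y]$ is blocked at level $j$ for more than a quarter of the points $y\in Q$. Let $D_Q$ be the union of these cells, and $\beta_Q=|D_Q|/|Q|$.

\begin{lemma}\label{lem:xray}
We have $\beta_Q\le\beta_Q^{1-1/d}\le Cb_Q$.
\end{lemma}

\begin{proof}
Let $y,y'$ be independent and uniform in $3Q$, and $x_t=y+t(y'-y)$ for $t\in[0,1/2]$. The density of $(x_t,y')$ is at least $|3Q|^{-2}$ on $Q^2$. If $[x_t,y']$ is blocked, so is $[y,y']$. Hence
\[
\beta_Q\le C\,\EE\big[\1_{[y,y']\text{ blocked}}\,\Xi\big],\qquad \Xi=\int_0^{1/2}\1_{D_Q}(x_t)\dd t .
\]
The density of $x_t$ is at most $C|Q|^{-1}$, and that of $(x_t,x_{t'})$ is at most $|t-t'|^{-d}|Q|^{-2}$. As $d\ge2$,
\[
\EE[\Xi^2]\le C\int_0^1\min(\beta_Q,\beta_Q^2t^{-d})\dd t\le C\beta_Q^{1+1/d}.
\]
The Cauchy-Schwarz inequality concludes the proof.
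\end{proof}

\subsection{One particle in a fixed field}\label{sec:one}

Let $J_B$ be the smallest level at which $B$ is not trapped, with $J_B=j_*+1$ if there is none. We view $J$ and $u$ as functions on $E$, equal to $J_B$ and $u_B$ on $B$. From now on, $D=\{J\ge1\}$ and $\beta=|D|L^{-d}$.

\begin{lemma}\label{lem:one}
Fix a configuration of $N-1$ particles, and let $m\propto e^{-h}$ be the associated probability measure on $E$. Let $\varphi>0$ be smooth with $m[\varphi^2]=1$, and let $p=\varphi^2m$. Then
\[
\Ent_m(\varphi^2)\le C\big(L^2m[|\na\varphi|^2]+\beta+p[J+u\1_D]\big).
\]
\end{lemma}

\begin{proof}
Write $I=L^2m[|\na\varphi|^2]$, $F=e^{-h}|\na\varphi|^2$ and $r=2d/(2d-1)$. Norms are taken with respect to the uniform probability on $E$. By~\eqref{eq:jensen}, $m$ is at most $C$ times this probability, and $L^2\|F\|_1\le I$.

For $x$ in a cube $Q$ of level $j$ and $\psi\ge0$, let
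\[
P_j\psi(x)=\frac1{|Q|}\int_Q\int_0^1\psi(x+t(y-x))\,\dd t\,\dd y .
\]
For fixed $t$, the average in $y$ is at most $2^d$ times the mean of $\psi$ on $x+[-tR_j,tR_j]^d$. By Young's convolution inequality,
\begin{equation}\label{eq:young}
\|P_j\psi\|_r\le C\int_0^1\Big(\frac L{tR_j}\Big)^{1/2}\dd t\ \|\psi\|_1\le C2^{j/2}\|\psi\|_1 .
\end{equation}
Suppose that the cell of $x$ is not trapped at level $j$. For at least three quarters of the points $y\in Q$, the segment $[x,y]$ is then within distance $r_0$ of an open segment. For these $y$,~\eqref{eq:resist} and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq:ray}
\int_{[x,y]}e^h\le CK_jR_j,\qquad \big(\operatorname{osc}_{[x,y]}\varphi\big)^2\le CK_jR_j^2\int_0^1F(x+t(y-x))\dd t .
\end{equation}
We split $\Ent_m(\varphi^2)=p[\ln\varphi^2]$ according to the value of $J$.

\emph{Case $J=0$.} Let $\bar\varphi$ be a median of $\varphi$ for the uniform probability. By~\eqref{eq:jensen}, $\bar\varphi\le C$. If $x\notin D$, then for at least a quarter of the points $y$, both~\eqref{eq:ray} holds with $j=0$ and $\bar\varphi$ lies between $\varphi(x)$ and $\varphi(y)$. So $(\varphi-\bar\varphi)^2\le CL^2P_0F$ outside $D$, and
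\begin{equation}\label{eq:sob}
\|(\varphi-\bar\varphi)^2\1_{D^c}\|_r\le CI .
\end{equation}
Let $\tilde\varphi$ equal $\varphi$ outside $D$ and $\bar\varphi$ on $D$. Rothaus' lemma~\cite[Lemma 5.1.4]{BGL} states that $\Ent_m((\psi+a)^2)\le\Ent_m(\psi^2)+2m[\psi^2]$ for every constant $a$. Jensen's inequality gives $\Ent_m(\psi^2)\le C\|\psi^2\|_r$. Hence $\Ent_m(\tilde\varphi^2)\le CI$. Since $m(D)\le C\beta$ and $m[\tilde\varphi^2]\le1+C\beta$,
\[
p[\1_{D^c}\ln\varphi^2]=\Ent_m(\tilde\varphi^2)+m[\tilde\varphi^2]\ln m[\tilde\varphi^2]-m(D)\bar\varphi^2\ln\bar\varphi^2\le C(I+\beta).
\]

\emph{Case $1\le J\le j_*$.} Let $v=(\varphi-\bar\varphi)_+$ and $\Pi=I+p(D)$. By~\eqref{eq:sob}, $\|v^2e^{-h}\|_1\le m[v^2]\le C\Pi$. If $J(x)=j$, at least half of the points $y\in Q$ satisfy both~\eqref{eq:ray} and $|x-y|\ge cR_j$. For these, the Cauchy-Schwarz inequality gives $\int_{[x,y]}e^{-h}\ge cR_j/K_j$, whence
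\[
\min_{[x,y]}v^2\le CK_j\int_0^1(v^2e^{-h})(x+t(y-x))\dd t .
\]
Adding the oscillation and averaging in $y$, we get $v^2\le CK_jP_j(v^2e^{-h}+L^2F)$ on $\{J=j\}$. By~\eqref{eq:young}, $\|v^2\1_{J=j}\|_r\le C2^j\Pi$.

Let $\mathcal A=\{1\le J\le j_*,\ \varphi\ge2\bar\varphi\}$. On this set $\varphi\le2v$, so summing over $j$ gives $\|4^{-J}\varphi^2\1_{\mathcal A}\|_r\le C\Pi$. Jensen's inequality and $p(\mathcal A)\le1$ then yield
\[
p\big[\1_{\mathcal A}\ln(4^{-rJ}\varphi^{2r-2})\big]\le p(\mathcal A)\ln\frac{(C\Pi)^r}{p(\mathcal A)}\le r\,p(\mathcal A)\ln\frac{C\Pi}{p(\mathcal A)}\le C\Pi .
\]
Where $\varphi<2\bar\varphi$, we have $\ln\varphi^2\le C$. As $p(D)\le p[J]$, this case contributes at most $C(I+p[J])$.

\emph{Case $J=j_*+1$.} Here $\ln L\le CJ$. On such a cell $B$, let $p_B$ be the Lebesgue density of $p(\cdot|B)$. Then $\varphi^2\le L^de^{u_B}p_B$ on $B$. By Jensen's inequality and the Sobolev inequality on $B$,
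\[
\int_Bp_B\ln p_B\le C+C\ln\Big(1+\int_B|\na\sqrt{p_B}|^2\Big)\le C+C\ln\Big(1+u_B^2+\frac{m[\1_B|\na\varphi|^2]}{p(B)}\Big).
\]
Thus $p[\1_B\ln\varphi^2]\le Cp(B)(J_B+u_B)+Cm[\1_B|\na\varphi|^2]$. Summing over these cells concludes the proof.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
For each $i$, apply Lemma~\ref{lem:one} to $\bx^{-i}$ and $\varphi=g/\mu_i[g^2]^{1/2}$, and integrate with respect to $\nu$. The quantities $u$, $J$, $D$ and $\beta$ can only increase when particle $i$ is put back, so we may compute them from $\bx$. After multiplying by $\e$, we get
\begin{equation}\label{eq:sum}
\e\,\mathcal T(g)\le CL^2\D(g)+C\,\nu\Big[L^d\beta+\sum_{B\subset D}\big(\M_B^2+J_B^2\big)\Big].
\end{equation}
If $J_B=j+1$, then $B$ is trapped in its cube $Q$ of level $j$. If this cube is dense, then $\M_B\ge c\rho_j\ge cJ_B$. For the other cubes we use Lemma~\ref{lem:xray}, and obtain
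\[
\sum_{B\subset D}J_B^2\le C\sum_{B\subset D}\M_B^2+C\sum_{j=0}^{j_*}(j+1)^2\sum_{Q\text{ of level }j}|Q|\,b_Q\1_{Q\text{ not dense}} .
\]
By Proposition~\ref{prop:blocked}, the last term has expectation at most $CL^2\D(g)+C\e\tau^3/L$ under $\nu$.

The cube of level $0$ is never dense, since $\rho_0\ge4^dA$. Lemma~\ref{lem:xray} and Proposition~\ref{prop:blocked} therefore give
\[
L^d\nu[\beta]\le L^d\nu[\beta^{1-1/d}]\le CL^2\D(g)+C\e/L .
\]
Inserting these bounds and Proposition~\ref{prop:high} in~\eqref{eq:sum},
\[
\e\,\mathcal T(g)\le C_\delta\big(L^2\D(g)+\e\tau^3/L\big)+C\delta\e(H+1).
\]
Divide by $\e$, take $L$ so large that $C_\delta\tau^3/L\le\delta$, and rename $\delta$.
\end{proof}

\section{Other proofs}\label{sec:other}

\subsection{Tensorisation of entropy}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
Convolving repeatedly with $\widehat W\ge0$ gives $0\le\widehat{W^n}\le\e_0^{1-n}\widehat W$ for all $n\ge1$. When $\e\le\e_0$, the Fourier transform of $1-e^{-\e W}$ is thus at least $\e\widehat W(1-\sum_{n\ge2}1/n!)\ge0$. This proves the last statement. Positive definiteness passes to $E$ by periodisation.

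For bounded $N$, the potential $U$ is bounded. The inequality then follows from tensorisation for product measures and the Holley-Stroock argument. So we assume that $N$ is large, and that $g$ is smooth and positive with $\mu[g^2]=1$.

\emph{Step 1: covariances.} Condition $\mu$ on all but $n\ge2$ particles. Call two of the remaining ones $x_1$ and $x_2$, with joint law $\mathsf m_2$ and common marginal $\mathsf m_1$. Let $\q(\psi,\psi')=-\operatorname{Cov}(\psi(x_1),\psi'(x_2))$ and $\q(\psi)=\q(\psi,\psi)$. We claim that
\begin{equation}\label{eq:cov}
0\le\q(\psi)\le\frac CN\,\mathsf m_1[\psi^2].
\end{equation}

For $n=2$, we have $\mathsf m_2=z^{-1}e^{-\e W(x_1-x_2)}m^{\otimes2}$, where the probability $m$ has density at most $CL^{-d}$. The operator $\mathsf K$ on $L^2(m)$ with kernel $1-e^{-\e W}$ is non-negative. It satisfies $\|\mathsf K\|\le\sup\mathsf K1\le C\e L^{-d}\le C/N$. In particular $z\ge1/2$ and $\mathsf m_1\ge m/2$. If $m[\psi]=0$, then
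\[
\q(\psi)=z^{-1}m[\psi\mathsf K\psi]+z^{-2}m[\psi\mathsf K1]^2 .
\]
Since $\q$ is unchanged by adding constants,~\eqref{eq:cov} follows.

Let $n\ge3$. By symmetry, $\psi(x_1)$ and $\psi(x_2)$ have the same conditional mean given $x_3,\dots,x_n$. Their covariance is thus at least the mean conditional covariance, which gives the upper bound. For the lower bound, we argue by induction on $n$. Consider the self-adjoint Markov operator $\mathsf T\psi(x_1)=\EE[\psi(x_2)|x_1]$ on $L^2(\mathsf m_1)$. Conditioning on $x_3$ and using the induction hypothesis gives $\mathsf T\le\mathsf T^2$. So every eigenvalue of $\mathsf T$ is non-positive or equal to $1$. As its kernel is continuous and positive, $\mathsf T$ is compact and the eigenvalue $1$ is simple. Hence $\mathsf T\le0$ on centred functions, which means $\q\ge0$.

Next, let $\varphi$ be a probability density with respect to $\mathsf m_1$, and split $\varphi-1=(\min(\varphi,\sqrt N)-1)+(\varphi-\sqrt N)_+$. With $\Phi(x)=x\ln x-x+1$, we have
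\[
(\min(x,\sqrt N)-1)^2\le2\sqrt N\,\Phi(x),\qquad (x-\sqrt N)_+\le\frac{C}{\ln N}\Phi(x).
\]
For the first part we use~\eqref{eq:cov}. For the second we use that $\q(\psi)\le\mathsf m_1[\psi]^2\le\mathsf m_1[\psi]$ when $0\le\psi\le\varphi$. Since $\q$ is a non-negative quadratic form, we get
\begin{equation}\label{eq:qent}
\q(\varphi)\le\frac C{\ln N}\Ent_{\mathsf m_1}(\varphi).
\end{equation}

\emph{Step 2: entropies of marginals.} Let $\nu=g^2\mu$. Let $H_k$ be the relative entropy between the marginals of $\nu$ and $\mu$ on a set of $k$ labels, averaged over this set. Put $\Delta_k=H_k-H_{k-1}\ge0$. By the chain rule, $\Ent_\mu(g^2)=\sum_k\Delta_k$ and $\mathcal T(g)=N\Delta_N$.

Condition on $k-1$ particles, so that $n=N-k+1\ge2$ remain. Let $\varphi_i\mathsf m_1$ and $\nu_{ij}$ be the conditional laws of $x_i$ and $(x_i,x_j)$ under $\nu$. The entropy inequality and $\ln x\le x-1$ give
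\[
\mathcal H(\nu_{ij}|\mathsf m_2)-\Ent_{\mathsf m_1}(\varphi_i)-\Ent_{\mathsf m_1}(\varphi_j)\ge-\ln\mathsf m_2[\varphi_i\otimes\varphi_j]\ge\q(\varphi_i,\varphi_j).
\]
Since $\q(\sum_i\varphi_i)\ge0$, we have $\sum_{i\neq j}\q(\varphi_i,\varphi_j)\ge-\sum_i\q(\varphi_i)$. Average over the $n(n-1)$ pairs and over the conditioning, and use~\eqref{eq:qent}. The average of $\mathcal H(\nu_{ij}|\mathsf m_2)$ is $\Delta_k+\Delta_{k+1}$, so
\[
\Delta_{k+1}\ge\Big(1-\frac C{(N-k)\ln N}\Big)\Delta_k .
\]
For $N$ large, the product of these factors over $k<N$ is bounded below by a positive constant. Thus $\Delta_k\le C\Delta_N$ for all $k$, which concludes the proof.
\end{proof}

\subsection{The final result}

\begin{proof}[Proof of Theorem~\ref{thm:final}]
Theorems~\ref{thm:tensor} and~\ref{thm:compare}, with $\delta$ small enough, give for all Lipschitz $g$
\begin{equation}\label{eq:defective}
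\Ent_\mu(g^2)\le CL^2\mu[|\na g|^2]+\tfrac12\mu[g^2].
\end{equation}
If $\mu(g\neq0)\le1/2$, the left-hand side is at least $\mu[g^2]\ln2$. As $\ln2>1/2$, we get $\mu[g^2]\le CL^2\mu[|\na g|^2]$ for such functions. Apply this to the positive and negative parts of $g$ minus a median. It follows that $\operatorname{Var}_\mu(g)\le CL^2\mu[|\na g|^2]$ for all $g$. Rothaus' lemma and~\eqref{eq:defective}, applied to $g-\mu[g]$, now give $\lambda_{N,L}\ge1/(CL^2)$.

Since $\lambda_{N,L}$ is at most the spectral gap, it remains to bound the gap from above. Let $F=\sum_i\psi(x_i/L)$, with $\psi$ a fixed non-constant smooth function on the unit torus. By translation invariance, $\mu[|\na F|^2]=cNL^{-2}$. For the generator $\mathcal L$ of~\eqref{eq:langevin}, Bochner's identity reads
\[
\mu[(\mathcal LF)^2]=\mu\Big[|\na^2F|^2+\e\sum_{i<j}(\na_iF-\na_jF)\cdot\na^2W(x_i-x_j)(\na_iF-\na_jF)\Big].
\]
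This is at most $CNL^{-4}$, because $|\na_iF-\na_jF|\le CL^{-2}$ when $|x_i-x_j|\le1$, and this event has probability at most $CL^{-d}$. Finally $\mu[|\na F|^2]^2\le\operatorname{Var}_\mu(F)\,\mu[(\mathcal LF)^2]$, so that $\mu[|\na F|^2]\le CL^{-2}\operatorname{Var}_\mu(F)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mix}]
By Girsanov's theorem, the entropy of $\nu_{L^2}$ relative to the law at time $L^2$ of the process without drift is at most $L^2\|\na U\|_\infty^2\le CL^2N^3$. The latter law has density at most $C^Ne^{\|U\|_\infty}$ with respect to $\mu$. Hence $\mathcal H(\nu_{L^2}|\mu)\le CL^2N^3$. For $t\ge L^2$, we conclude with Theorem~\ref{thm:final} and Pinsker's inequality. For $t\le L^2$ the bound is trivial.
\end{proof}

\end{document}
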